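\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hd}[1]{\par\bigskip\noindent{\bf #1}}
\begin{document}
\title{Subgroups of CAT(0) Groups with a Regular Element
Satisfy the Tits Alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A finitely generated linear group is virtually solvable or contains the
free group $F_2$ of rank two. This is the Tits alternative \cite{T}. To
prove it one finds an element with contracting dynamics, uses the Zariski
topology to put a conjugate of it in general position, and plays ping-pong.

A CAT(0) group is a group $\Gamma$ that acts properly and cocompactly by
isometries on a proper CAT(0) space $X$. A long-standing question
\cite{Be} asks whether every subgroup $G<\Gamma$ is virtually abelian or
contains $F_2$. Like the almost geodesic completeness established by
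Ontaneda \cite{O}, this is a basic property of word hyperbolic groups whose
usual proof needs thin triangles. The natural candidates for Tits'
contracting element are the following. We write $P(h)$ for the union of all
lines parallel to an axis of $h$.
\medskip

{\it A hyperbolic isometry $h$ is regular if it acts as a translation on
some flat $F$ and $P(h)$ lies in a bounded neighborhood of $F$.}
\medskip

Examples are the $\R$-regular elements of a semisimple Lie group, and the
isometries of a product of trees that are hyperbolic on each factor.

When $F$ is a line, $h$ has rank one. It then acts on $\partial X$ with
north-south dynamics and ping-pong works as it does in a hyperbolic group
\cite[III.3]{Ba}. When $\dim F\geq 2$ two things go wrong. High powers of
$h$ are only known to push open sets towards Tits balls, so errors can add
up along a long word. Also, there is no Zariski topology, and no
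decomposition of $\partial X$ into Weyl chambers, to supply general
position. We show that one regular element is nevertheless enough.

\hd{Theorem A.} {\it Let $\Gamma$ act properly and cocompactly by
isometries on a proper CAT(0) space $X$. A subgroup $G<\Gamma$ that
contains a regular element is virtually abelian or contains $F_2$.}
\bigskip

No cell structure, bound on dimension or extension of geodesics is assumed,
and the stabilizer of $F$ in $G$ may be cyclic.

We deduce Theorem A from a statement that needs no discreteness,
cocompactness or periodicity. Let $\angle$ be the Tits angle and put
$\ip{\zeta}{\eta}=\cos\angle(\zeta,\eta)$. Topological terms refer to the
cone topology of $\partial X$, while {\it diameter} and {\it Tits-compact}
refer to $\angle$. Fix $o\in X$. As usual, $a,b\in\partial X$ are {\it dual}
for $G$ if there are $\gamma_i\in G$ with $\gamma_i o\to a$ and
$\gamma_i^{-1}o\to b$. We call $(a,b)$ a {\it regular pair} if
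$\angle(a,b)=\pi$ and there is $C\geq 1$ such that, for every $t>0$, the set
$$S_t=\{\zeta\in\partial X\,:\,\ip{\zeta}{a}+\ip{\zeta}{b}\geq -t\}$$
is a finite union of sets of diameter at most $Ct$. The endpoints of an axis
of a regular element of $\Gamma$ form a regular pair (Lemma 4.1).

\hd{Theorem B.} {\it Let $G$ act by isometries on a proper CAT(0) space $X$
with finite dimensional Tits boundary, and suppose that some regular pair
$(a,b)$ is dual for $G$. Then $G$ contains $F_2$ or preserves a nonempty
Tits-compact subset of $\partial X$.}
\bigskip

The second case occurs for groups of Euclidean motions and for groups that
fix a point at infinity.

Theorem B rests on two propositions, in which we keep its hypotheses and
the notation $\gamma_i$, $C$. A {\it minimal set} is a minimal nonempty
closed $G$-invariant set. For a minimal set $Z\subset\partial X$,
$c\in\{a,b\}$ and $t>0$, put
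$$\varphi_c(Z)=\sup_{\zeta\in Z}\,(-\ip{\zeta}{c}),\quad
V^c_t=\{\zeta\in Z:\ip{\zeta}{c}<t-\varphi_c(Z)\},\quad K_t=Z\cap S_t .$$
Thus $V^c_t$ consists of the points of $Z$ that are nearly as far from $c$
as possible. Since $\angle$ is lower semicontinuous, $V^c_t$ is a nonempty
open subset of $Z$ and $K_t$ is closed.

\hd{Proposition A.} {\it Let $Z$ be a minimal set and $U$ a neighborhood of
$K_t$ in $Z$. If $L\subset V^b_t$ and $L'\subset V^a_t$ are compact, then
$\gamma_iL\subset U$ and $\gamma_i^{-1}L'\subset U$ for all large $i$.}

\hd{Proposition B.} {\it Suppose that $G$ preserves no nonempty Tits-compact
set. Then there is a minimal set $Z$ with the following property. For all
small $t>0$, all $c\in\{a,b\}$ and all $\varepsilon>0$ there is a finitely
supported probability measure $m$ on $G$ such that}
$$m\{g\,:\,fK_t\subset gV^c_t\}\geq 1-\varepsilon
\qquad\mbox{\it for every } f\in G .$$

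\hd{Proof of Theorem B from Propositions A and B.}
Suppose that $G$ preserves no nonempty Tits-compact set and take $Z$ from
Proposition B. It is complete for $\angle$, so it is not totally bounded.
Take $t$ small enough that $Z$ is not a finite union of sets of diameter at
most $Ct$. Then $K=K_t$ is nowhere dense in $Z$, since otherwise finitely
many translates of $K$ would cover $Z$. By Proposition A, $K\neq\emptyset$.

Put $V_1=V_2=V^a_t$ and $V_{-1}=V_{-2}=V^b_t$. Let $f_0=1$ and pick
$f_{\pm1},f_{\pm2}$ independently at random, each with the corresponding law
from Proposition B for $\varepsilon=1/17$. With positive probability all
sixteen inclusions
$$f_jK\subset f_kV_k\qquad(k\neq 0,\ j\neq k)$$
hold, and we fix such a choice. The open set $\bigcap_{k\neq0} f_kV_k$
contains $K$, so it contains a point $\zeta$ that lies in no $f_jK$. Choose a
compact neighborhood $U$ of $K$ that satisfies the same sixteen inclusions,
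with $\zeta$ in no $f_jU$.

For $k=1,2$ put $s_k=f_k\gamma_if_{-k}^{-1}$ and $s_{-k}=s_k^{-1}$. If $i$ is
large, Proposition A gives
$$s_k\zeta\in f_kU,\qquad s_k(f_jU)\subset f_kU
\qquad(j,k\in\{\pm1,\pm2\},\ j\neq -k).$$
So a nonempty reduced word in $s_1,s_2$ sends $\zeta$ into some $f_kU$, and
is not the identity. Hence $s_1,s_2$ generate $F_2$.
\bigskip

Regularity can be checked in several ways. In Corollaries A and C, $\Gamma$
and $X$ are as in Theorem A.

\hd{Corollary A.} {\it Let $h\in\Gamma$ have infinite order. Suppose that
every nontrivial power of $h$ has virtually abelian centralizer in $\Gamma$
and that every $\langle h\rangle$-orbit in $\partial P(h)$ is finite. Then
every subgroup containing $h$ is virtually abelian or contains $F_2$. If all
elements of infinite order have these two properties, the same conclusion
holds for every subgroup of $\Gamma$.}

\hd{Corollary B.} {\it Let $M$ be a closed Riemannian manifold of
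nonpositive curvature and let $h\in\pi_1M$ be represented by a closed
geodesic. Suppose that every nontrivial power of $h$ has virtually abelian
centralizer, and that every eigenvalue of modulus one of the linearized
Poincar\'e map of the geodesic is a root of unity. Then every subgroup
containing $h$ is virtually abelian or contains $F_2$.}

\hd{Corollary C.} {\it Let $A\cong\Z^k$ be a subgroup of $\Gamma$ acting by
translations on a $k$-flat that bounds no flat half-space. (Such a flat
exists if $X$ has no $(k+1)$-flat.) Then there are finitely many subgroups
of infinite index in $A$ such that every $G<\Gamma$ containing an element of
$A$ outside their union is virtually abelian or contains $F_2$.}
\bigskip

These results do not settle the question for all CAT(0) groups, since a
subgroup need not contain a regular element. The alternative is known for
cube complexes \cite{SW}, for $2$-dimensional complexes \cite{OP} and for
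closed analytic $4$-manifolds \cite{X}; see \cite{JW} for visibility spaces.
For versions of regularity in higher rank see \cite{CC,CZ,S1}. In Euclidean
buildings free subgroups can be built from regular geodesics by a Morse lemma,
which uses the chamber structure \cite[\S7]{S2}.

Section 1 sets up the Tits cone and the enveloping semigroup. Section 2
proves Proposition A and constructs proximal minimal sets. The main new step
is the proof of Proposition B, in section 3. Theorem A and the corollaries
are proved in section 4.

Proposition A is a form of the $\pi$-convergence of Papasoglu and Swenson
\cite{PS}. The use of pointwise limits of group elements as $1$-Lipschitz
maps of the Tits boundary comes from Guralnik and Swenson \cite{GS}. Lemma
4.2 follows arguments of Adams and Ballmann \cite{AB} and of Caprace and
Monod \cite{CM,CM2}.

\hd{1. Definitions.}
\medskip

Our reference for CAT(0) geometry is \cite{BH}. Let $(T,\rho)$ be the
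Euclidean cone over $(\partial X,\angle)$. It is a complete CAT(0) space
\cite[II.9.13, II.3.14]{BH}, and $\partial X$ is its unit sphere. For
$x=r\zeta$ and $y=s\eta$ write $|x|=r$ and $\ip{x}{y}=rs\ip{\zeta}{\eta}$, so
that
$$\rho(x,y)^2=|x|^2+|y|^2-2\ip{x}{y}.$$
On $\partial X$ we have $\rho\leq\angle\leq\frac{\pi}{2}\rho$. For
$\eta\in\partial X$ the function $x\mapsto-\ip{x}{\eta}$ is the Busemann
function of the ray $s\mapsto s\eta$ of $T$. So $\ip{\,\cdot\,}{\eta}$ is
concave and $1$-Lipschitz.

The {\it dimension} of a metric space means here the supremum of the covering
dimensions of its compact subsets \cite{K}. In sections 1--3 the hypotheses
of Theorem B are in force, so $n=\dim T$ is finite.

\hd{Lemma 1.1.} {\it Let $Q\subset T$ be nonempty, bounded, closed and
convex. Let $\Psi$ be a family of nonnegative continuous concave functions on
$Q$, each of which is at least $s$ at some point. Then there is one point
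$x\in Q$ with $\psi(x)\geq s/(n+1)$ for all $\psi\in\Psi$.}

\hd{Proof.} Let $\psi_j(y_j)\geq s$ for $j=1,\dots,n+1$. Put $x_1=y_1$ and
let $x_j$ be the point a fraction $1/j$ of the way from $x_{j-1}$ to $y_j$.
A concave function is, at $x_{n+1}$, at least its average over the $y_j$.
Hence any $n+1$ of the closed convex sets $\{\psi\geq s/(n+1)\}$ meet. By
Helly's theorem in dimension $n$ \cite[Theorem 1.1]{I}, any finitely many of
them meet. Finally, bounded closed convex subsets of a complete CAT(0) space
with the finite intersection property have a common point \cite{AKP}.
\bigskip

Let $B$ be the closed unit ball of $T$. Its {\it weak topology} is the
quotient topology from $[0,1]\times\partial X$, where $\partial X$ has the
cone topology. This topology is compact and metrizable, and
$\ip{\,\cdot\,}{\cdot\,}$ is weakly upper semicontinuous on $B\times B$
\cite[II.9.5]{BH}.

Let $E$ be the closure of the image of $G$ in $B^B$ under pointwise weak
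convergence. This is the {\it enveloping semigroup}, and $Ex$ is the weak
closure of $Gx$. Each $p\in E$ satisfies $p(r\zeta)=r\,p(\zeta)$, preserves
norms and does not decrease $\ip{\,\cdot\,}{\cdot\,}$. So $p$ is
$1$-Lipschitz for $\rho$. By Ellis' theory \cite{Au} there is an idempotent
$u\in E$ such that $H=uEu$ is a group with identity $u$. We fix such a $u$.

The set $B_u=u(B)$ is the fixed set of a $1$-Lipschitz map, so it is
$\rho$-closed and convex. The group $H$ acts on $B_u$ by $1$-Lipschitz maps,
hence by isometries. As $up$ agrees with $upu$ on $B_u$, {\it every $p\in E$
is isometric on $B_u$.} Let $D$ be the set of points of $\partial X\cap B_u$
fixed by $H$. It is $\rho$-complete.

\hd{Lemma 1.2.} {\it If $\zeta_0\in D$, then $Z=E\zeta_0$ is a minimal set
and $u(Z)=\{\zeta_0\}$.}

\hd{Proof.} For $p\in E$ we have $u(p\zeta_0)=upu\,\zeta_0=\zeta_0$. In
particular every orbit closure in $Z$ contains $\zeta_0$.
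\bigskip

For $c\in\{a,b\}$ and $x\in B$ put
$$\varphi_c(x)=\sup_{g\in G}\,(-\ip{x}{gc}).$$
This function is convex, $1$-Lipschitz, $G$-invariant and weakly lower
semicontinuous. Therefore $\varphi_c(px)\leq\varphi_c(x)$ for all $p\in E$.
It follows that $\varphi_c$ is constant on each minimal set $Z$, and its
value there is the number $\varphi_c(Z)$ of the introduction.

\hd{2. Proof of Proposition A, and Proximal Sets.}

\hd{Lemma 2.1.} {\it Let $g_i$ be isometries of $X$ with $g_io\to\xi$ and
$g_i^{-1}o\to\eta$, where $\xi,\eta\in\partial X$. If $\zeta_i\to\zeta$ and
$g_i\zeta_i\to\zeta'$ in $\partial X$, then
$\ip{\zeta}{\eta}+\ip{\zeta'}{\xi}\geq0$.}

\hd{Proof.} Let $r_\eta$ be the ray from $o$ to $\eta$, and $\beta_\zeta$ the
Busemann function of $\zeta$ that vanishes at $o$. We use the slope formula
\cite[\S3]{KLM}
\begin{equation}
\lim_{s\to\infty}\beta_\zeta(r_\eta(s))/s=-\ip{\zeta}{\eta}.
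\end{equation}
Fix $s>0$. Along $[o,g_i^{-1}o]$, the increment of the convex function
$\beta_{\zeta_i}$ over the first subsegment of length $s$ is at most its
increment over the last one. Move the last one by $g_i$ and let
$i\to\infty$. We get
$\beta_\zeta(r_\eta(s))\leq-\beta_{\zeta'}(r_\xi(s))$. Now apply (1).

\hd{Proof of Proposition A.} If the first assertion fails, then along a
subsequence there are $\zeta_i\to\zeta$ in $L$ with
$\gamma_i\zeta_i\to\zeta'\in Z\setminus K_t$. By Lemma 2.1,
$$\ip{\zeta'}{a}\geq-\ip{\zeta}{b}>\varphi_b(Z)-t\geq-\ip{\zeta'}{b}-t ,$$
so $\zeta'\in K_t$, a contradiction. The second assertion is symmetric.
\bigskip

The next two lemmas use that finitely many translates of $V^b_t$ cover $Z$,
by minimality.

\hd{Lemma 2.2.} {\it If $G$ preserves no nonempty Tits-compact set, then
$D\neq\emptyset$.}

\hd{Proof.} Take a minimal set $Z$ in the limit set of $G$, and put
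$W=u(Z)=Z\cap B_u$. Let $q\in E$ be a cluster point of $(\gamma_i)$. For
$f\in G$, Proposition A shows that $qf^{-1}$ maps $W\cap fV^b_t$ into $K_t$,
and it does so isometrically. As $t$ is arbitrary, $W$ is totally bounded,
hence Tits-compact. Since $Z$ is minimal, $H$ is transitive on $W$. So the
compact isometry group of $W$ preserves a probability measure $\mu$ of full
support.

Let $x$ be the barycenter of $\mu$, that is, the unique point of $T$
minimizing
$$y\mapsto\int\rho(y,\zeta)^2\,d\mu(\zeta)=|y|^2+1-2\int\ip{y}{\zeta}\,d\mu(\zeta).$$
It lies in every closed convex set containing $W$. So it lies in $B_u$ and
is fixed by $H$. If $x\neq0$, then $x/|x|\in D$.

Suppose that $x=0$. Each $p\in E$ maps $B_u$ isometrically onto a closed
convex set and fixes $0$, so $p_*\mu$ has barycenter $0$ too. This means that
\begin{equation}
\int\ip{p\zeta}{\xi}\,d\mu(\zeta)\leq0\qquad(p\in E,\ \xi\in\partial X).
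\end{equation}
Let $\eta\in Z$. Choose $g_i\in G$ with $g_i^{-1}o\to\eta$ and
$g_io\to\xi$ for some $\xi$, and let $p$ be a cluster point of $(g_i)$. Lemma
2.1 gives $\ip{\zeta}{\eta}\geq-\ip{p\zeta}{\xi}$ for every $\zeta$. Using
(2) twice we obtain
$$\int\ip{\zeta}{\eta}\,d\mu(\zeta)\geq0\geq\int\ip{\zeta}{u\eta}\,d\mu(\zeta).$$
But $\ip{\zeta}{u\eta}=\ip{u\zeta}{u\eta}\geq\ip{\zeta}{\eta}$ for
$\zeta\in W$. Hence $\ip{\zeta}{u\eta}=\ip{\zeta}{\eta}$ for all $\zeta\in W$,
and the choice $\zeta=u\eta$ gives $\eta=u\eta$. Thus $Z=W$ is Tits-compact,
contrary to the hypothesis.

\hd{Lemma 2.3.} {\it Let $\zeta_0\in D$ and let $\nu_0$ be a Borel
probability measure on $Z=E\zeta_0$. Then the weak* closure of $G\nu_0$
contains the point mass at $\zeta_0$.}

\hd{Proof.} Let ${\cal M}$ be a minimal subset of this closure. Fix $t>0$,
and for $z\in Z$ put $N(z)=\{\zeta\in Z:\rho(\zeta,z)\leq Ct\}$. The relation
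$\zeta\in N(z)$ is closed in $Z\times Z$, so $\nu(N(z))$ is upper
semicontinuous in $(z,\nu)$. Hence $\max_z\nu(N(z))$ is upper semicontinuous
in $\nu$. Being invariant, it has a constant value $\alpha$ on ${\cal M}$.

Suppose that $\alpha<1$. Write some $\nu\in{\cal M}$ as a sum $\nu_1+\nu_2$
of nonnegative measures, where $\nu_1$ has mass $\alpha$ and is carried by a
ball $N(z_1)$. After a translation, $\nu_2$ gives positive mass to a compact
subset of $V^b_t$. Apply $\gamma_i$ and replace $(z_1,\nu_1,\nu_2)$ by a
subsequential limit. Then $\nu_1+\nu_2$ is still in ${\cal M}$, $\nu_1$ is
still carried by $N(z_1)$, and $\nu_2(K_t)>0$ by Proposition A. Since $(a,b)$
is regular, $\nu_2(N(z_2))>0$ for some $z_2\in Z$. By Lemma 1.2 there is a
sequence in $G$ along which both $z_1$ and $z_2$ tend to $\zeta_0$. In the
limit we get a measure in ${\cal M}$ that gives $N(\zeta_0)$ mass greater
than $\alpha$, which is absurd.

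So $\alpha=1$ for every $t$, and ${\cal M}$ consists of point masses. As $Z$
is minimal, it contains the one at $\zeta_0$.

\hd{3. Proof of Proposition B.}
\medskip

The plan is to choose $Z$ so that $\varphi_a+\varphi_b$ is almost as small as
possible. If general position fails, then for each $g$ we can decrease
$-\ip{\,\cdot\,}{gc}$ by a multiple of $t$, by moving a distance $O(t)$ from a
fixed point $\zeta_0\in Z$ in a direction that depends on $g$. Helly's theorem
gives one direction that works for all $g$. The new point may lie inside the
unit sphere of $T$, but only by $O(t^2)$. So pushing it back to the sphere
costs less than we have gained, and this contradicts the choice of $Z$.
\medskip

Put $\Phi=\varphi_a+\varphi_b$ and $\sigma=1/(2C(n+1)^2)$. The function
$\Phi$ is bounded and continuous on the complete metric space $D$, which is
nonempty by Lemma 2.2. Ekeland's variational principle \cite{E} provides
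$\zeta_0\in D$ with
\begin{equation}
\Phi(\zeta)\geq\Phi(\zeta_0)-\sigma\rho(\zeta,\zeta_0)
\qquad\mbox{for all }\zeta\in D .
\end{equation}
Let $Z=E\zeta_0$. We prove the proposition for every $t>0$ such that
$\delta=Ct$ is less than $\sigma$. Fix $t$, $c$ and $\varepsilon$, and suppose
that no measure $m$ as in the statement exists.

For $z\in Z$ define
$$Q(z)=\{x\in B:\ip{x}{z}\geq1-\delta^2/2,\ \
\varphi_a(x)\leq\varphi_a(Z),\ \ \varphi_b(x)\leq\varphi_b(Z)\}.$$
This set is $\rho$-closed and convex, and it contains every $\zeta\in Z$ with
$\rho(\zeta,z)\leq\delta$. The relation $x\in Q(z)$ is $G$-invariant and
weakly closed in $B\times Z$. For $g\in G$ let
$$\psi_g(x)=\ip{x}{gc}+\varphi_c(Z).$$
Each $\psi_g$ is concave, and is nonnegative on every $Q(z)$. Moreover
$\psi_g(fx)=\psi_{f^{-1}g}(x)$, and a point $\zeta\in Z$ lies outside
$gV^c_t$ exactly when $\psi_g(\zeta)\geq t$.

\hd{Claim 1.} {\it There are $z_1,\dots,z_k\in Z$ and $x_j\in Q(z_j)$ such
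that, whenever $fK_t\not\subset gV^c_t$, we have $\psi_g(fx_j)\geq t/(n+1)$
for some $j$.}
\medskip

Since $(a,b)$ is regular, $K_t\subset Q(z_1)\cup\dots\cup Q(z_k)$ for
suitable $z_j\in K_t$. Apply Lemma 1.1 to $Q(z_j)$ and to those $\psi_g$ that
are at least $t$ somewhere on $Q(z_j)$, and call the resulting point $x_j$. If
$fK_t\not\subset gV^c_t$, then $\psi_{f^{-1}g}$ is at least $t$ at a point of
some $Q(z_j)$, and so $\psi_{f^{-1}g}(x_j)\geq t/(n+1)$.

\hd{Claim 2.} {\it Each $\psi_g$ is at least $t/(n+1)$ somewhere on
$Q(\zeta_0)$.}
\medskip

Let $\Omega$ be the space of all tuples $(z'_j,x'_j)_{j\leq k}$ with
$z'_j\in Z$ and $x'_j\in Q(z'_j)$, with the weak topology. It is a compact
metrizable $G$-space. Let $\omega\in\Omega$ be the tuple of Claim 1. Let
$\Omega_g$ be the closed set of tuples with $\psi_g(x'_j)\geq t/(n+1)$ for some
$j$. Then $f\Omega_g=\Omega_{fg}$.

Given a nonempty finite set $J\subset G$, form the matrix with rows $f\in G$
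and columns $g\in J$ whose entry is $1$ if $f\omega\in\Omega_g$ and $0$
otherwise. It has finitely many distinct rows. By our assumption and Claim 1,
for each probability measure on $J$ some row has average at least
$\varepsilon$. By von Neumann's minimax theorem, some convex combination of the
rows has all its entries at least $\varepsilon$. In other words there is a
probability measure $\lambda$ on $\Omega$ with
$\lambda(\Omega_g)\geq\varepsilon$ for all $g\in J$.

Each condition $\lambda(\Omega_g)\geq\varepsilon$ is weak* closed. By
compactness, the set ${\cal L}$ of probability measures that satisfy it for all
$g\in G$ is nonempty. This set is also compact and $G$-invariant. Take
$\lambda\in{\cal L}$ and apply Lemma 2.3 to the average of the distributions of
$z'_1,\dots,z'_k$. Passing to a limit of translates of $\lambda$, we get a
measure in ${\cal L}$ for which $z'_1=\dots=z'_k=\zeta_0$ almost surely. So every
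$\Omega_g$ contains such a tuple, and the claim follows.

\hd{Claim 3.} {\it There is a point $x\in Q(\zeta_0)\cap B_u$, fixed by $H$,
with $\varphi_c(x)\leq\varphi_c(Z)-t/(n+1)^2$.}
\medskip

Let $Q'$ be the set of points of $Q(\zeta_0)$ that satisfy this inequality. It
is closed and convex, and it is nonempty by Claim 2 and Lemma 1.1. An element of
$H$ fixes $\zeta_0$, does not decrease $\ip{\,\cdot\,}{\cdot\,}$ and does not
increase $\varphi_a$ or $\varphi_b$. So $H$ maps $Q'$ into $Q'\cap B_u$. We take
for $x$ the circumcenter of an $H$-orbit in $Q'\cap B_u$.
\bigskip

For this point, $|x|\geq\ip{x}{\zeta_0}\geq1-\delta^2/2>0$. Hence
$\zeta_1=x/|x|$ lies in $D$, and
$$\rho(\zeta_1,x)\leq\delta^2/2,\qquad\rho(\zeta_1,\zeta_0)\leq\delta .$$
Now $\Phi$ is $2$-Lipschitz, $t/(n+1)^2=2\sigma\delta$ and $\delta<\sigma$.
Therefore
$$\Phi(\zeta_1)\leq\Phi(x)+\delta^2\leq\Phi(\zeta_0)-2\sigma\delta+\delta^2
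<\Phi(\zeta_0)-\sigma\delta .$$
This contradicts (3). Proposition B is proved, and with it Theorem B.

\hd{4. Proof of Theorem A and the Corollaries.}
\medskip

From here on $\Gamma$ acts properly and cocompactly on $X$. By
\cite[Theorem C]{K} the Tits boundary of $X$ is finite dimensional and the
dimensions of flats in $X$ are bounded. Elements of $\Gamma$ of infinite order are
hyperbolic, and the centralizer of such an element $h$ acts cocompactly on the
union ${\rm Min}(h)$ of its axes \cite{R}. Every ascending chain of virtually
abelian subgroups of $\Gamma$ stabilizes \cite[II.7.5]{BH}.

\hd{Lemma 4.1.} {\it The endpoints $a,b$ of an axis of a regular element
$h\in\Gamma$ form a regular pair.}

\hd{Proof.} Let $F$ be the flat in the definition and $P=P(h)$. Since
$F\subset{\rm Min}(h)\subset P$, the centralizer of $h$ acts cocompactly on $P$.
Take $o\in F$ and let $\chi=\beta_a+\beta_b$. This convex function is
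nonnegative, and it vanishes at $y$ exactly when the rays from $y$ to $a$ and $b$
form a line. So its zero set is $P$. The centralizer fixes $a$ and $b$, so it
changes $\chi$ by constants, and these vanish because $\min\chi=0$.

By cocompactness there is $\kappa>0$ with $\chi\geq\kappa$ at all points at
distance $1$ from $P$. By convexity $\chi\geq\kappa\,(d(\,\cdot\,,P)-1)$
everywhere. If $\zeta\in S_t$, then (1) gives
$$\limsup_{s\to\infty}\ d(r_\zeta(s),F)/s\leq t/\kappa .$$
Hence there are points $y_s\in F$ with $d(o,y_s)=s$ and
$\limsup d(r_\zeta(s),y_s)/s\leq2t/\kappa$. Let $\eta\in\partial F$ be a limit
point of the $y_s$. Convexity of the metric gives
$d(r_\zeta(s),r_\eta(s))\leq2ts/\kappa$ for all $s$, so
$\rho(\zeta,\eta)\leq2t/\kappa$ \cite[II.9.8]{BH}. Since $\partial F$ is
Tits-compact, $S_t$ is a finite union of sets of $\rho$-diameter at most
$5t/\kappa$.

\hd{Lemma 4.2.} {\it A finitely generated subgroup $G<\Gamma$ preserves a
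nonempty closed convex subset $\R^l\times Y$ of $X$, together with its splitting,
such that no nonempty $G$-invariant subset of $\partial Y$ is Tits-compact.}

\hd{Proof.} Call a flat {\it stable} if it is at finite Hausdorff distance from
each of its $G$-translates. Points are stable. Take a stable flat of the largest
dimension $l$. The union of the flats parallel to it splits as $\R^l\times Y'$,
and $G$ preserves this set and its splitting.

We first show that $G$ fixes no point of $\partial Y'$. Suppose that a ray $r$ in
$Y'$ ends at a fixed point, and put $y_i=(0,r(i))$. Each element $g$ of a finite
symmetric generating set moves the $y_i$ a bounded distance. Choose
$f_i\in\Gamma$ with $f_iy_i$ bounded. By properness we may pass to a subsequence
along which each $f_igf_i^{-1}$ is constant. Multiplying the $f_i$ on the left by a
fixed element, we may assume that they centralize $G$. A subsequence of the flat
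half-spaces $f_i(\R^l\times r)$ converges to an $(l+1)$-flat. Each generator moves
$\R^l\times r$ into a bounded neighborhood of itself. The same bound holds for
$f_i(\R^l\times r)$, and therefore for the limit. So the limit is stable, contrary
to the choice of $l$.

A group with no fixed point at infinity in a proper CAT(0) space preserves a
minimal nonempty closed convex set \cite[Proposition 4.1]{CM}. Let $Y\subset Y'$ be
such a set. The Euclidean de Rham factor of $Y$ is preserved by $G$
\cite[II.6.15]{BH}, so it is trivial by the choice of $l$.

Suppose that $G$ preserves a nonempty Tits-compact subset of $\partial Y$. This set
has a compact isometry group, so it carries a $G$-invariant probability measure
$\mu$. The function $\chi=\int\beta_\zeta\,d\mu(\zeta)$ is convex on $Y$, and $G$
changes it by constants. If $\chi$ had no minimum, its nonempty sublevel sets would
have empty intersection. The intersection of their boundaries would then have a
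canonical center \cite[Proposition 3.2]{CM}, fixed by $G$. So $\chi$ has a minimum,
and by the minimality of $Y$ it is constant. It follows that $\beta_\zeta$ is affine
along geodesics for every $\zeta$ in the support of $\mu$. But a proper CAT(0) space
with an affine Busemann function and no Euclidean factor has a point at infinity
fixed by all its isometries \cite[\S1]{AB}. This is a contradiction.

\hd{Proof of Theorem A.} Let $h\in G$ be regular and suppose that $G$ does not
contain $F_2$. The group $G$ is an ascending union of finitely generated subgroups
containing $h$. By the chain condition it is enough to show that these are virtually
abelian, so we assume that $G$ is finitely generated.

Take $\R^l\times Y$ from Lemma 4.2 and move $o$ into it. The points $a=\lim h^io$
and $b=\lim h^{-i}o$ lie in its boundary, and they form a regular pair by Lemma 4.1.
The Tits cone of a product is the product of the Tits cones. Since $\ip{a}{b}=-1$ we
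can write $a=(v,sa')$ and $b=(-v,sb')$ with $0\leq s\leq1$, where, if $s>0$, the
points $a',b'\in\partial Y$ are at angle $\pi$.

Suppose that $s>0$. Then $a',b'$ are dual for the action of $G$ on $Y$. For
$\zeta\in\partial Y$ we have
$\ip{\zeta}{a}+\ip{\zeta}{b}=s\,(\ip{\zeta}{a'}+\ip{\zeta}{b'})$, so $(a',b')$ is a
regular pair in $\partial Y$. By Theorem B and Lemma 4.2, $G$ contains $F_2$, which
we have excluded.

Thus $s=0$. Then $\partial Y\subset S_t$ for all $t$, so $\partial Y$ is
Tits-compact, and Lemma 4.2 shows that it is empty. Hence $Y$ is compact and $G$ acts
properly on $\R^l$. By Bieberbach's theorem $G$ is virtually abelian modulo a finite
normal subgroup. Being finitely generated, it is virtually abelian.

\hd{Remark.} For finitely generated $G$ this proof uses only that some regular pair
is dual for $G$. The pair need not come from an axis.
\bigskip

The corollaries all use the following criterion.

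\hd{Lemma 4.3.} {\it Let $A<\Gamma$ act cocompactly by translations on a flat $F$. If
$h\in A$ is hyperbolic and $\partial P(h)=\partial F$, then $h$ is regular.}

\hd{Proof.} The convex set $P(h)$ contains $F$ and is $A$-invariant. If it had points
arbitrarily far from $F$, we could translate by $A$ the shortest segments from $F$ to
these points and pass to a limit. This would give a ray $r$ in $P(h)$ with
$d(r(s),F)=s$, whose endpoint is not in $\partial F$.

\hd{Proof of Corollary A.} The centralizers of the elements $h^{j!}$ form an
ascending chain, which stabilizes. So, replacing $h$ by a power, we may assume that all
its nontrivial powers have the same centralizer, and that $h$ lies in a free abelian
subgroup $A$ of finite index in this centralizer. By the flat torus theorem $A$ acts
cocompactly by translations on a flat $F$. It also acts cocompactly on each
${\rm Min}(h^j)$, so $\partial\,{\rm Min}(h^j)=\partial F$.

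A point $\zeta\in\partial P(h)$ is fixed by some $h^j$ with $j\geq1$. The displacement
of $h^j$ does not increase along a ray from $F$ to $\zeta$, so this ray stays in
${\rm Min}(h^j)$ and $\zeta\in\partial F$. By Lemma 4.3 the element $h$ is regular, and
Theorem A applies. The last assertion follows because every torsion subgroup of
$\Gamma$ is finite, by a theorem of Hou, Izeki, Ji, Karlsson and Wu
\cite[Theorem 1.1]{H}.

\hd{Proof of Corollary B.} Lift the closed geodesic to an axis of $h$. The element $h$
acts by an orthogonal map on the space of parallel Jacobi fields along this axis. Its
eigenvalues there are roots of unity, by the hypothesis on the Poincar\'e map, so some
power $h^j$ acts trivially. For $\zeta\in\partial P(h)$ the unit vectors along the axis
that point to $\zeta$ form a parallel Jacobi field. Hence $h^j\zeta=\zeta$, and
Corollary A applies.

\hd{Proof of Corollary C.} Let $F$ be the flat. If $k=1$, all nontrivial elements of
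$A$ have rank one and are regular, so let $k\geq2$. In Stadler's terminology $F$ is a
periodic Morse flat. By \cite{S1} there are finitely many proper great subspheres of
$\partial F$ such that every other point of $\partial F$ has a Tits neighborhood
contained in $\partial F$. The translation vectors that lie in the span of one of these
subspheres form a subgroup of infinite index in $A$.

Let $h\in A$ lie in none of these subgroups. The boundary of $P(h)$ is a spherical
suspension whose poles are the endpoints of an axis. Each of its meridians starts inside
$\partial F$, so it is a meridian of $\partial F$. Thus $\partial P(h)=\partial F$, and
we conclude by Lemma 4.3 and Theorem A.

\end{document}
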